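\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\hypersetup{urlcolor=blue, citecolor=red}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[On the periodicity of flat geodesics]
      {On the periodicity of flat geodesics on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact connected surface with a $C^{10}$ Riemannian metric which is not flat. We prove that every geodesic along which the curvature vanishes is closed, and that these geodesics have bounded length. Nothing is assumed about the sign of the curvature or about its zero set. For nonpositive curvature and genus $\geq 2$, this proves the conjecture that flat geodesics are closed and lie in finitely many homotopy classes. It also gives the ergodicity of the geodesic flow on smooth surfaces of genus $\geq 2$ without focal points. For metrics of class $C^3$, where non-closed flat geodesics can exist, we prove that the flat geodesics still have zero Liouville measure.
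\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian surface without boundary. Throughout the paper we assume that its curvature $K$ is not identically zero. We write $\Phi^t$ for the geodesic flow on the unit tangent bundle $T^1M$, $\nu$ for the normalized Liouville measure, and $\gamma_v$ for the geodesic with initial velocity $v$. Our subject is the compact invariant set
$$\Lambda:=\{v\in T^1M: K(\gamma_v(t))=0 \ \text{ for all } t\in \mathbb{R}\}.$$
The geodesics $\gamma_v$ with $v\in\Lambda$ are called \emph{flat}. In nonpositive curvature they are exactly the geodesics along which the flow has no hyperbolicity at all. Their complement is described by a theorem of Pesin \cite{P}. For the form stated here, see \cite[Chapter 12]{BP} together with \cite[Lemma 1.1]{W} and \cite[Theorems 1.3 and 1.4]{WLW}.

\begin{theorem}[Pesin]\label{Pesin}
Suppose that $M$ has genus $\geq 2$, and that the metric is either $C^3$ with $K\leq 0$, or $C^\infty$ without focal points. Then the restriction of $\Phi^t$ to $T^1M\setminus\Lambda$ is ergodic with respect to $\nu$.
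\end{theorem}

The expected description of $\Lambda$ itself is the following. It is Conjecture 1.2 in \cite{W}, and the problem is attributed to A.~Katok in \cite{RRW}. Its first assertion is the subject of Burns' Question 6.2.1 in \cite{BM}.

\begin{conjecture}\label{conjecture}
On a smooth compact surface of genus $\geq 2$ with $K\leq 0$, every flat geodesic is closed, and the flat geodesics belong to finitely many homotopy classes.
\end{conjecture}

Cao and Xavier \cite{CX} showed that the geodesics of a flat strip are closed; see \cite{GKT} for an analogous fact about polygonal billiards. Wu \cite{W} proved Conjecture \ref{conjecture} when $\{K<0\}$ has finitely many connected components. According to \cite{RRW}, Brin, Burago and Ivanov also had an unpublished proof under this hypothesis. Wu, Liu and Wang \cite{WLW} extended the result, with the same hypothesis, to surfaces without focal points. Recently F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW} proved that $\nu(\Lambda)=0$, and hence ergodicity, for every $C^{3+\mathrm{Lip}}$ metric with $K\leq 0$ in genus $\geq 2$. Partial results in that direction are due to Liu and Liu \cite{LL} and to Lefeuvre \cite{L}. The theorem of \cite{RRW} does not exclude non-closed flat geodesics, and Conjecture \ref{conjecture} is recorded there as open. Some smoothness is needed for it, since Qiu \cite{Q} has constructed a $C^{3,1/3}$ metric with $K\leq 0$ which has a non-closed flat geodesic.

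In this paper we prove Conjecture \ref{conjecture}. It turns out that neither the sign of $K$ nor the genus plays a role, and that flatness in positive time is enough. So we define
$$\Lambda^+:=\{v\in T^1M: K(\gamma_v(t))=0 \ \text{ for all } t\geq 0\}.$$
The proof is divided into two theorems. The first describes $\Lambda^+$ near a periodic orbit.

\begin{theorem}\label{A}
Suppose that the metric is $C^5$. Every periodic vector $v_0$ has a neighborhood $U$ such that the vectors in $U\cap\Lambda^+$ are periodic, with bounded periods.
\end{theorem}

For smooth surfaces with $K\leq 0$ or without focal points, it was known that non-closed flat orbits cannot accumulate on closed ones (\cite[Theorem 1.5]{W}, \cite[Theorem 1.6]{WLW}). The second theorem is the principal new step, because it produces periodic orbits.

\begin{theorem}\label{B}
Suppose that the metric is $C^{10}$. If $K$ and its derivatives of order at most $8$ vanish along a complete geodesic, then this geodesic is closed.
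\end{theorem}

The estimate behind Theorem \ref{B} can also be averaged over $\Lambda$. This gives the measure zero statement of \cite{RRW} with no sign condition and with less regularity.

\begin{theorem}\label{C}
If the metric is $C^3$, then $\nu(\Lambda)=0$. In particular, the geodesic flow of every $C^3$ metric with $K\leq 0$ on a surface of genus $\geq 2$ is ergodic.
\end{theorem}

Theorems \ref{A} and \ref{B} together yield our main result.

\begin{theorem}\label{Main}
Let $M$ be a compact connected surface without boundary, with a $C^{10}$ metric such that $K\not\equiv 0$. Then there is $\ell>0$ such that every $v\in\Lambda^+$ is periodic with period at most $\ell$. In particular, all flat geodesics are closed, and they belong to finitely many free homotopy classes.
\end{theorem}

Flat tori show that the hypothesis $K\not\equiv0$ is necessary.

\begin{corollary}\label{cor}
Let $M$ be a smooth surface of genus $\geq 2$ without focal points, for instance with $K\leq 0$. Then $\Lambda$ consists of finitely many isolated periodic orbits and of the vectors tangent to finitely many flat strips of closed geodesics. The geodesic flow is ergodic with respect to $\nu$.
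\end{corollary}

Thus Conjecture \ref{conjecture} holds. Since distinct periodic orbits are at positive distance from each other, Question 4.1 of \cite{W} has a negative answer. We note that forthcoming work on invariant measures on $\Lambda$ and on the case of no focal points is announced in \cite{RRW}.

Two ideas come from earlier work. Lemmas \ref{sweep} and \ref{drift} are a quantitative substitute for the area argument of \cite[Lemma 3.7]{W}, which rests on a theorem of Ruggiero \cite{R}. The proofs of Theorems \ref{B} and \ref{C} conclude in the same way as \cite{RRW}: a density on $M$ built from flat geodesics has small gradient, although it vanishes on an open set. In \cite{RRW} the gradient is estimated by heat regularization and the Guillemin--Kazhdan identity \cite{GK}, starting from the indicator function of $\Lambda$ in $L^2(\nu)$. We use instead Stokes' theorem on the overlap of two thin strips (Lemma \ref{crossing}), which applies to a single geodesic.

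Section 2 collects the facts we need about Fermi coordinates. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Section 3. Section 4 contains the proofs of Theorem \ref{Main} and Corollary \ref{cor}, and a question about regularity.

\section{Preliminaries}

The metric is always at least $C^3$. Passing to a double cover if necessary, we assume that $M$ is oriented, and we write $v^\perp$ for the rotation of $v$ by $\pi/2$. The area element is $dA$, and $d$ denotes both the distance on $M$ and the Sasaki distance on $T^1M$. Unless we say otherwise, $C$ and $c$ are positive constants which depend only on the surface and on some cutoff functions fixed below. The value of $C$ may change from line to line.

\subsection{Fermi coordinates}
For $v\in T^1M$ and $(x,y)\in\mathbb{R}^2$, put
\begin{equation}\label{e:frame}
e_2(x,y):=\Phi^y\big((\Phi^xv)^\perp\big),\qquad e_1(x,y):=-e_2(x,y)^\perp,
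\end{equation}
and let $E_v(x,y)\in M$ be the footpoint of this positive orthonormal frame. We abbreviate $K(E_v(x,y))$ to $K(x,y)$. Then $E_v(x,0)=\gamma_v(x)$, $\partial_yE_v=e_2$ and $\partial_xE_v=Je_1$, where
$$J_{yy}+KJ=0,\qquad J(x,0)=1,\qquad J_y(x,0)=0.$$

Fix a point $q\in M$ with $K(q)\neq 0$. By compactness, we can fix $\rho\in(0,1)$ such that $2\rho$ is less than the injectivity radius, $K$ has no zero in the ball $B(q,2\rho)$, and for every $v\in T^1M$:
\begin{itemize}
\item $\frac12\leq J\leq 2$ on the strip $S:=\mathbb{R}\times(-\rho,\rho)$;
\item $E_v$ is injective on every square $(x-\rho,x+\rho)\times(-\rho,\rho)$.
\end{itemize}
So $E_v:S\to M$ is an orientation preserving local isometry for the metric $J^2dx^2+dy^2$. On $S$ we have
\begin{equation}\label{e:Jy}
|J_y(x,y)|\leq 2\Big|\int_0^y|K(x,s)|\,ds\Big|.
\end{equation}
The frame is parallel in the $y$ direction, and $\nabla_{\partial_x}e_2=\nabla_{\partial_y}(Je_1)=J_ye_1$. Hence its connection form is
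\begin{equation}\label{e:connection}
\langle\nabla e_1,e_2\rangle=-J_y\,dx .
\end{equation}

For $(x,y)\in S$ and $|\theta|<\pi/2$, define
$$\Psi_v(x,y,\theta):=\cos\theta\, e_1(x,y)+\sin\theta\, e_2(x,y)\in T^1M.$$
Note that $\Psi_v(x,y,\theta)=\Psi_{\Phi^xv}(0,y,\theta)$. By \eqref{e:connection}, such a vector is parallel along a curve if and only if $d\theta=J_y\,dx$ along it. Therefore an orbit through a point $\Psi_v(x_0,y_0,\theta_0)=\Phi^{\tau_0}w$ can be written as
\begin{equation}\label{e:graph}
\Phi^{\tau(x)}w=\Psi_v(x,y(x),\theta(x))
\end{equation}
for as long as $|y|<\rho$ and $|\theta|<\pi/2$, where
\begin{equation}\label{e:ode}
y'=J\tan\theta,\qquad \theta'=J_y,\qquad \tau'=J/\cos\theta .
\end{equation}

The surfaces $\Psi_v(0,\cdot,\cdot)$ are transverse to the flow. By the inverse function theorem and compactness, whenever $d(v,w)$ is small enough there are $t,y,\theta$ with
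\begin{equation}\label{e:box}
\Phi^tw=\Psi_v(0,y,\theta),\qquad |t|+|y|+|\theta|\leq C\,d(v,w).
\end{equation}

\subsection{Order of vanishing of the curvature}
In this subsection the metric is $C^{10}$, so $K$ is $C^8$. Let $\Lambda_*$ be the set of vectors $v$ such that $\partial_y^jK(x,0)=0$ for all $x\in\mathbb{R}$ and $0\leq j\leq 8$. This is an invariant subset of $\Lambda$, and it consists of the vectors considered in Theorem \ref{B}. Since $\partial_y^8K=\nabla^8K(e_2,\dots,e_2)$ and $\nabla^8K$ is uniformly continuous, Taylor's formula gives
\begin{equation}\label{e:little}
K(x,y)=o(y^8)\ \text{ as } y\to0,\quad\text{uniformly in } v\in\Lambda_* \text{ and } x\in\mathbb{R}.
\end{equation}

Accumulation of flat geodesics forces $K$ to vanish to high order. High order vanishing of $K$ is also the basis of the ergodicity criterion in \cite{LL}.

\begin{lemma}\label{omega}
If $v\in\Lambda^+$ is not periodic, then its $\omega$-limit set $\omega(v)$ is contained in $\Lambda_*$.
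\end{lemma}

\begin{proof}
Let $w\in\omega(v)$, and use the Fermi coordinates of $w$. By \eqref{e:box} there are distinct times $t_n\to+\infty$ with $\Phi^{t_n}v=\Psi_w(0,y_n,\theta_n)$ and $(y_n,\theta_n)\to(0,0)$. As $v$ is not periodic, we may assume $(y_n,\theta_n)\neq(0,0)$ for all $n$.

Fix $X>0$. For large $n$, the solution $(y_n(x),\theta_n(x))$ of \eqref{e:ode} with these initial values exists on $[-X,X]$, and it tends to zero uniformly as $n\to\infty$. Since $v\in\Lambda^+$ and $t_n\to+\infty$, we have $K(x,y_n(x))=0$ on $[-X,X]$ for large $n$. By uniqueness of solutions, $y_n(x)$ and $\theta_n(x)$ never vanish together. So the zeros of $y_n(\cdot)$ are simple, and there are finitely many of them.

Consequently, for all $x\in[-X,X]$ outside a countable set, the function $K(x,\cdot)$ vanishes on a sequence of nonzero numbers tending to $0$. Its Taylor polynomial of degree $8$ at $0$ must then be zero. By continuity this holds for every $x\in[-X,X]$, and $X$ is arbitrary.
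\end{proof}

\subsection{Two uses of the point $q$}
The hypothesis $K\not\equiv0$ enters only through the fact that flat geodesics stay away from $q$. We exploit this with the next two elementary lemmas.

\begin{lemma}\label{descent}
There is $m_0\in(0,\rho/2)$ with the following property. Let $d(z,q)\geq\rho$, and let $\xi$ be the initial velocity of a minimizing geodesic from $z$ to $q$. If $u\in T^1_zM$ makes an angle at most $\pi/3$ with $\xi$, then
$$d(\exp_z(su),q)\leq d(z,q)-s/4\qquad\text{for } 0\leq s\leq m_0.$$
\end{lemma}

\begin{proof}
Let $z'=\exp_z(\rho\xi)$. The function $d(\cdot,z')$ has gradient $-\xi$ at $z$, and its Hessian on $B(z,\rho/2)$ is bounded by $C$. So $d(\exp_z(su),z')\leq\rho-s/2+Cs^2$. Now add $d(z',q)=d(z,q)-\rho$.
\end{proof}

\begin{lemma}\label{poincare}
If $F\in C^1(M)$ vanishes on $B(q,\rho)$, then
$$\Big(\int_MF\,dA\Big)^2\leq C\int_M|\nabla F|^2\,dA.$$
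\end{lemma}

\begin{proof}
The mean value $\bar F$ of $F$ satisfies $\bar F^2\operatorname{Area}B(q,\rho)\leq\int_M(F-\bar F)^2dA$. Apply the Poincar\'e inequality on the connected surface $M$.
\end{proof}

\section{Main Construction}

We study a thin strip around a flat geodesic and the way it overlaps itself. There are two estimates. The first says that nearly parallel overlaps are rare: otherwise the successive turns of the geodesic would lie side by side and travel across the whole surface. The second says that overlaps at larger angles contribute almost nothing to the Dirichlet energy of a function carried by the strip. Theorem \ref{A} uses the first estimate, Theorem \ref{C} the second, and Theorem \ref{B} both.

\begin{definition}
A \emph{return} of $v\in T^1M$ is a triple $(p,y,\theta)$, with $p\in\mathbb{R}$, such that $\Phi^pv=\Psi_v(0,y,\theta)$. It is \emph{trivial} if $y=\theta=0$.
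\end{definition}

\subsection{Proof of Theorem \ref{A}}
In this subsection the metric is $C^5$. We first bound the time during which a flat geodesic can run beside itself.

\begin{lemma}\label{sweep}
Let $v\in\Lambda^+$, $m>0$ and $P\geq1$. Let $y,\theta,\tau$ be continuous functions on a compact interval $I\subset[0,\infty)$ such that, for all $x\in I$, we have $\Phi^{\tau(x)}v=\Psi_v(x,y(x),\theta(x))$ and
$$m\leq|y(x)|\leq m_0,\qquad |\theta(x)|\leq\tfrac1{10},\qquad |\tau(x)-x|\leq P.$$
Then $m|I|\leq CP$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_v$, and let $\sigma=\pm1$ be the sign of $y$, which is constant on $I$. Suppose that $[x-P,x+P]\subset I$. Since $\tau(x-P)\leq x\leq\tau(x+P)$, there is $x^-\in[x-P,x+P]$ with $\tau(x^-)=x$. Each of the four points
$$\gamma(x+m),\qquad\gamma(x-m),\qquad\gamma(\tau(x)),\qquad\gamma(x^-)$$
has the form $\exp_{\gamma(x)}(su)$ with $m\leq s\leq m_0$. The corresponding unit vectors $u$ are
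$$\dot\gamma(x),\qquad-\dot\gamma(x),\qquad\sigma\dot\gamma(x)^\perp,\qquad-\sigma e_2(x^-,y(x^-)).$$
As $\dot\gamma(x)=\Psi_v(x^-,y(x^-),\theta(x^-))$, the last vector makes an angle at most $\frac1{10}$ with $-\sigma\dot\gamma(x)^\perp$. Thus every direction at $\gamma(x)$ is within an angle $\frac\pi4+\frac1{10}<\frac\pi3$ of one of the four. Also $d(\gamma(x),q)\geq2\rho$, because $K(\gamma(x))=0$. By Lemma \ref{descent}, there is $x'\in[x-P,x+P]$ with
$$d(\gamma(x'),q)\leq d(\gamma(x),q)-m/4 .$$
Starting at the midpoint of $I$, we can repeat this step $\lfloor|I|/(2P)\rfloor$ times. Hence $m\lfloor|I|/(2P)\rfloor\leq4\operatorname{diam}M$, and the lemma follows since $m<1$.
\end{proof}

Where the curvature is small, two nearby geodesics separate almost linearly. This turns Lemma \ref{sweep} into a lower bound for the time of a return.

\begin{lemma}\label{drift}
There are constants $m_1\in(0,1)$ and $C_1\geq1$ with the following property. Let $(p,y_0,\theta_0)$ be a return of $v\in\Lambda^+$, let $T\geq1$, and suppose that
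$$m:=\max\{|y_0|,\,T|\theta_0|\}\in(0,m_1].$$
Let $(y,\theta,\tau)$ be the solution of \eqref{e:ode} with value $(y_0,\theta_0,p)$ at $x=0$. Assume that for every $x\in[0,T]$ at which the solution is defined and satisfies
\begin{equation}\label{e:region}
|y(x)|\leq3m,\qquad|\theta(x)|\leq2m/T,\qquad|\tau(x)-x-p|\leq1,
\end{equation}
we have
\begin{equation}\label{e:smallK}
|K(x,s)|\leq\frac1{100\,T^2}\qquad\text{for } |s|\leq3m.
\end{equation}
Then $mT\leq C_1(|p|+1)$.
\end{lemma}

\begin{proof}
We take $m_1\leq\min\{m_0/3,1/20\}$. Let $[0,X]\subset[0,T]$ be the largest interval on which \eqref{e:region} holds. By \eqref{e:Jy} and \eqref{e:smallK}, for $x\in[0,X]$ and $|s|\leq3m$ we have
$$|J_y(x,s)|\leq\frac{6m}{100\,T^2},\qquad|J(x,s)-1|\leq\frac{m^2}{T^2}.$$
So \eqref{e:ode} gives, on $[0,X]$,
$$|\theta-\theta_0|\leq\frac{6m}{100\,T},\qquad|y'-\theta|\leq C\frac{m^3}{T^3},\qquad|\tau'-1|\leq C\frac{m^2}{T^2}.$$
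If $m_1$ is small enough, it follows that
$$|y(x)-y_0-\theta_0x|\leq m/8,\qquad|\tau(x)-x-p|\leq1/2.$$
Hence all the inequalities in \eqref{e:region} are strict at $X$, and so $X=T$.

If $|y_0|\geq m/2$, let $I=[0,T/4]$. Otherwise $T|\theta_0|=m$, and we let $I=[3T/4,T]$. In both cases $|y_0+\theta_0x|\geq m/4$ on $I$, so that $m/8\leq|y|\leq m_0$ on $I$. In view of \eqref{e:graph}, we can apply Lemma \ref{sweep} with $m/8$ in place of $m$ and with $P=|p|+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $p_0\geq10$ be a multiple of the period of $v_0$, and put $H:=2C_1(p_0+2)$. In this proof the constants $C$ may depend on $p_0$. Suppose that $v\in\Lambda^+$ is not periodic with period at most $3p_0$. We obtain a contradiction when $v$ is close enough to $v_0$.

By \eqref{e:box} applied to $w=\Phi^{p_0}v$, the vector $v$ has a return $(p,y_0,\theta_0)$ with $|p-p_0|\leq1$. This return is nontrivial, and $(y_0,\theta_0)$ tends to zero as $v\to v_0$. Put
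$$m:=\max\big\{|y_0|,\sqrt{H|\theta_0|}\big\},\qquad T:=H/m.$$
Then $m=\max\{|y_0|,T|\theta_0|\}$, and $m>0$ is as small as we wish.

We check the hypothesis of Lemma \ref{drift}. Let $x\in[0,T]$ satisfy \eqref{e:region}. Put $w=\Phi^xv$ and $p'=\tau(x)-x\in[p_0-2,p_0+2]$. Then $d(\Phi^{p'}w,w)\leq Cm$, and therefore $d(\Phi^{2p'}w,w)\leq Cm$. By \eqref{e:box}, $w$ has three returns $(p_j,y_j,\theta_j)$, $j=1,2,3$, with $|y_j|\leq Cm$ and
$$p_1=0,\qquad|p_2-p'|\leq1,\qquad|p_3-2p'|\leq1.$$
Since $0=p_1<p_2<p_3\leq3p_0$, our assumption on $v$ shows that the three pairs $(y_j,\theta_j)$ are distinct. Let $y_j(\cdot)$ be the first component of the solution of \eqref{e:ode} starting from $(y_j,\theta_j)$ at $x$. Two of these functions with the same value at $x$ have different derivatives there. So for $x'>x$ close to $x$ the three numbers $y_j(x')$ are distinct. They are zeros of $K(x',\cdot)$, because $v\in\Lambda^+$. Since $\partial_y^3K$ is bounded, the remainder formula for polynomial interpolation gives
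$$|K(x',s)|\leq C\prod_{j=1}^3|s-y_j(x')|.$$
Letting $x'\to x$, we get $|K(x,s)|\leq Cm^3$ for $|s|\leq3m$. For small $m$ this is less than $m^2/(100H^2)$, which proves \eqref{e:smallK}.

Lemma \ref{drift} now gives $H=mT\leq C_1(p_0+2)$, contrary to the choice of $H$.
\end{proof}

\subsection{Crossing strips}
In this subsection the metric is $C^3$. We fix nonnegative functions $a\in C_c^\infty(0,1)$ and $b\in C_c^\infty(-1,1)$, each with integral $1$, such that $b\geq\frac12$ on $[-\frac12,\frac12]$. Let $L\geq1$ and $0<r<\rho/2$, and put
$$R:=[0,L]\times[-r,r]\subset S.$$
By the choice of $\rho$, a point of $M$ has at most $CL$ preimages in $R$ under any $E_v$. For $f\in C_c^\infty(-1,1)$ we define a function and a vector field on $M$ by
$$F_v^f(z):=\sum a(x/L)f(y/r),\qquad G_v(z):=\sum a(x/L)\,b'(y/r)\,e_2(x,y),$$
where both sums are over the points $(x,y)\in R$ with $E_v(x,y)=z$. The summands are compactly supported in the interior of $R$, and $E_v$ is a local diffeomorphism. So $F_v^f$ is $C^1$, and $F_v^f$, $\nabla F_v^f$ and $G_v$ are continuous in $(v,z)$. Since $\nabla y=e_2$ and $|\nabla (a(x/L))|\leq C/L$, we have
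\begin{equation}\label{e:gradient}
\big|\nabla F_v^b-r^{-1}G_v\big|\leq C.
\end{equation}

Given $v_1,v_2\in T^1M$, possibly equal, we record the overlaps of their strips by
$$\widehat W:=\{(\zeta_1,\zeta_2)\in S\times S:E_{v_1}(\zeta_1)=E_{v_2}(\zeta_2)\},\qquad W:=\widehat W\cap(R\times R).$$
The natural map $\widehat W\to M$ is a local homeomorphism, and we use it to make $\widehat W$ an oriented Riemannian surface. The two projections $\widehat W\to S$ are then local isometries. The set $W$ is compact, and its area is at most $CL^2r$. We write $\zeta_i=(x_i,y_i)$. Quantities evaluated at $\zeta_i$ refer to the Fermi coordinates of $v_i$.

Let $\alpha:\widehat W\to\mathbb{R}/2\pi\mathbb{Z}$ be the oriented angle from $e_1(\zeta_1)$ to $e_1(\zeta_2)$. The connection forms of the two frames differ by $d\alpha$. With \eqref{e:connection}, this gives the second of the identities
\begin{equation}\label{e:forms}
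dy_1\wedge dy_2=\sin\alpha\,dA,\qquad d\alpha=J_y(\zeta_1)\,dx_1-J_y(\zeta_2)\,dx_2 .
\end{equation}
For $\eta>0$ we use the weight
$$\beta(\alpha):=\frac{\eta^2}{\eta^2+\sin^2\alpha},$$
which is small unless the two strips are nearly parallel.

If two strips in the Euclidean plane cross, then functions of their transverse coordinates with mean zero are orthogonal in $L^2$. The next lemma is the version of this fact that we need.

\begin{lemma}\label{crossing}
Let $f\in C_c^\infty(-1,1)$ have integral zero, and let $\eta>0$. Then both $\big|\int_MF_{v_1}^fF_{v_2}^f\,dA\big|$ and $\big|\int_M\langle G_{v_1},G_{v_2}\rangle\,dA\big|$ are at most
$$C\int_W\Big(1+\frac r{\eta^2}\big(|J_y(\zeta_1)|+|J_y(\zeta_2)|\big)\Big)\beta(\alpha)\,dA+\frac{CL}\eta,$$
where for the first integral $C$ also depends on $f$.
\end{lemma}

\begin{proof}
Put $\chi=a(x_1/L)a(x_2/L)$. Expanding the sums, we see that both integrals have the form
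$$\mathcal I=\int_{\widehat W}\chi\,f(y_1/r)f(y_2/r)\,\kappa(\alpha)\,dA.$$
In the first case $\kappa=1$. In the second case $\kappa=\cos$ and $f=b'$, which also has integral zero. Write
$$\kappa=\kappa\beta+h\sin\alpha,\qquad h(\alpha):=\frac{\kappa(\alpha)\sin\alpha}{\eta^2+\sin^2\alpha},$$
and note that $|h|\leq1/\eta$ and $|h'|\leq3\beta/\eta^2$. The term $\kappa\beta$ contributes at most $C\int_W\beta\,dA$ to $|\mathcal I|$.

For the other term, let $g_i:=\int_{-r}^{y_i}f(s/r)\,ds$. Then $|g_i|\leq Cr$ and $|dg_i|\leq C$. Moreover $g_i=0$ for $|y_i|\geq r$, because $f$ has integral zero. Thus $\chi\,h(\alpha)\,g_1\,dg_2$ is a $C^1$ form on $\widehat W$ supported in the compact set $W$. By \eqref{e:forms} and Stokes' theorem, the contribution of $h\sin\alpha$ to $\mathcal I$ is
$$\int_{\widehat W}\chi\,h(\alpha)\,dg_1\wedge dg_2=-\int_{\widehat W}g_1\big(\chi\,h'(\alpha)\,d\alpha+h(\alpha)\,d\chi\big)\wedge dg_2 .$$
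Since $|dx_i|\leq2$, we have $|d\chi|\leq C/L$ and $|d\alpha|\leq2|J_y(\zeta_1)|+2|J_y(\zeta_2)|$. So the last integral is bounded in absolute value by
$$\frac{Cr}{\eta^2}\int_W\big(|J_y(\zeta_1)|+|J_y(\zeta_2)|\big)\beta(\alpha)\,dA+\frac{Cr}{L\eta}\operatorname{Area}(W).$$
The lemma follows, as $\operatorname{Area}(W)\leq CL^2r$ and $r<1$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Now the metric is $C^{10}$. Let $\epsilon\in(0,1)$. By \eqref{e:little}, there is $s_\epsilon\in(0,\rho/6)$ such that for all $v\in\Lambda_*$ and all $x$,
\begin{equation}\label{e:eps}
|K(x,y)|\leq\frac{\epsilon^2}{100}\Big(\frac y3\Big)^8\qquad\text{for } |y|\leq6s_\epsilon .
\end{equation}
We shall decrease $s_\epsilon$ finitely many times. It is important that the constants $C$ and $c$ do not depend on $\epsilon$.

\begin{proposition}\label{slow}
Let $v\in\Lambda_*$ and $0<s\leq s_\epsilon$. If $(p,y_0,\theta_0)$ is a nontrivial return of $v$ with $|y_0|\leq2s$ and $|\theta_0|\leq\epsilon(2s)^5$, then
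$$|p|\geq1+\frac c{\epsilon s^3}.$$
\end{proposition}

\begin{proof}
We may assume $2s_\epsilon\leq m_1$. Put
$$m:=\max\big\{|y_0|,(|\theta_0|/\epsilon)^{1/5}\big\}\in(0,2s],\qquad T:=\frac1{\epsilon m^4}\geq1.$$
Then $m=\max\{|y_0|,T|\theta_0|\}$, and \eqref{e:eps} gives \eqref{e:smallK} for every $x$. By Lemma \ref{drift},
$$C_1(|p|+1)\geq\frac1{\epsilon m^3}\geq\frac1{8\epsilon s^3}.$$
It suffices to take $c=1/(16C_1)$ and $s_\epsilon^3\leq c/2$.
\end{proof}

On a non-closed geodesic, this limits the number of nearly parallel sheets of the strip above a given point.

\begin{lemma}\label{count}
Let $v\in\Lambda_*$ be non-periodic, let $r\leq s\leq s_\epsilon$, and let $\xi\in T^1_zM$. The number of points $\zeta\in R$ with
$$E_v(\zeta)=z\qquad\text{and}\qquad|\sin\angle(\xi,e_1(\zeta))|\leq\epsilon s^5$$
is at most $C(1+\epsilon s^3L)$.
\end{lemma}

\begin{proof}
Divide these points into two classes, according as $e_1(\zeta)$ is close to $\xi$ or to $-\xi$. Let $\zeta=(x,y)$ and $\zeta'=(x',y')$ be distinct points of one class. The angle between $e_1(\zeta)$ and $e_1(\zeta')$ is at most $4\epsilon s^5$. It is enough to show that $|x-x'|\geq c/(\epsilon s^3)$.

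Follow the geodesic $t\mapsto E_v(x',t)$ from $t=y'$ to $t=0$. It starts at $z$ and has length at most $r<\rho/2$. So it lifts through $E_v$ to a path $(\bar x(t),\bar y(t))$ in $S$ starting at $\zeta$. The endpoint $(x'',y'')$ of the lift satisfies $|x''-x|\leq2r$ and $|y''|\leq2r$. Let $\theta(t)$ be the angle from $e_1(\bar x(t),\bar y(t))$ to the parallel field $e_1(x',t)$. The velocity of the geodesic is perpendicular to this field, so $|d\bar x/dt|\leq2|\sin\theta|$. By \eqref{e:connection},
$$|d\theta/dt|=|J_y|\,|d\bar x/dt|\leq C|\theta|.$$
If $s_\epsilon$ is small, Gronwall's inequality shows that the final angle $\theta''$ satisfies $|\theta''|\leq8\epsilon s^5\leq\epsilon(2s)^5$. At $t=0$ we have
$$\Phi^{x'}v=e_1(x',0)=\Psi_v(x'',y'',\theta'').$$
In other words, $(x'-x'',y'',\theta'')$ is a return of $\Phi^{x''}v\in\Lambda_*$.

If this return were trivial, then $x'=x''$, since $v$ is not periodic. We would get $|x-x'|\leq2r<\rho$, contrary to the injectivity of $E_v$ on squares. So Proposition \ref{slow} applies, and $|x-x'|\geq|x'-x''|-2r\geq c/(\epsilon s^3)$.
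\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $v\in\Lambda_*$ is not periodic. Let $0<r\leq s_\epsilon$ and $L\geq1$. We use Lemma \ref{crossing} with $v_1=v_2=v$ and
$$\eta:=\epsilon r^5.$$
By \eqref{e:Jy} and \eqref{e:eps}, $|J_y|\leq\epsilon^2r^9=\eta^2/r$ on $R$. Hence
\begin{equation}\label{e:G}
\int_M|G_v|^2\,dA\leq C\int_W\beta(\alpha)\,dA+\frac{CL}\eta .
\end{equation}

Fix $\zeta_1\in R$. We estimate the sum of $\beta(\alpha)$ over all $\zeta_2$ with $(\zeta_1,\zeta_2)\in W$. Let $N\geq0$ be the largest integer with $2^Nr\leq s_\epsilon$. Apply Lemma \ref{count} with $\xi=e_1(\zeta_1)$ and $s=2^jr$, for $0\leq j\leq N$.
\begin{itemize}
\item At most $C(1+\epsilon r^3L)$ points have $|\sin\alpha|\leq\eta$. For these, $\beta\leq1$.
\item For $1\leq j\leq N$, at most $C(1+2^{3j}\epsilon r^3L)$ points have $2^{5(j-1)}\eta<|\sin\alpha|\leq2^{5j}\eta$. For these, $\beta\leq2^{-10(j-1)}$.
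\item At most $CL$ points remain. For these, $\beta\leq2^{-10N}\leq(2r/s_\epsilon)^{10}$.
\end{itemize}
We add these bounds and integrate over $\zeta_1\in R$. As $R$ has area at most $4Lr$,
\begin{equation}\label{e:weight}
\int_W\beta(\alpha)\,dA\leq CLr\big(1+\epsilon r^3L+(r/s_\epsilon)^{10}L\big).
\end{equation}

On the other hand, $F_v^b$ vanishes on $B(q,\rho)$, because $\gamma_v$ avoids $B(q,2\rho)$. Also
$$\int_MF_v^b\,dA=\int_Ra(x/L)\,b(y/r)\,J\,dx\,dy\geq Lr/2 .$$
By Lemma \ref{poincare} and \eqref{e:gradient},
$$L^2r^2\leq Cr^{-2}\int_M|G_v|^2\,dA+C.$$
We insert \eqref{e:G} and \eqref{e:weight}, divide by $L^2r^2$, and let $L\to\infty$. The result is
$$1\leq C\big(\epsilon+r^7s_\epsilon^{-10}\big).$$
Letting $r\to0$ gives $1\leq C\epsilon$. Since $C$ does not depend on $\epsilon$, this is false for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Here the metric is only $C^3$. This subsection is not needed for Theorem \ref{Main}. The invariance of $\nu$ takes the place of Lemma \ref{count}.

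\begin{lemma}\label{average}
For every $v_1\in T^1M$ and every continuous function $\lambda\geq0$ on $R$,
$$\int_{T^1M}\int_W\lambda(\zeta_1)\beta(\alpha)\,dA\,d\nu(v_2)\leq CLr\eta\int_R\lambda\,dx\,dy.$$
\end{lemma}

\begin{proof}
For $\xi\in T^1_zM$, let $\varphi(\xi)$ be the sum of $\lambda(\zeta_1)\beta(\angle(e_1(\zeta_1),\xi))$ over all $\zeta_1\in R$ with $E_{v_1}(\zeta_1)=z$. Since $\int_0^{2\pi}\beta\,d\alpha\leq2\pi\eta$, we have $\int\varphi\,d\nu\leq C\eta\int_R\lambda\,dx\,dy$. The inner integral in the lemma is at most $2\int_R\varphi(e_1(\zeta_2))\,dx_2\,dy_2$. For fixed $\zeta_2$, the map $v_2\mapsto e_1(\zeta_2)$ preserves $\nu$, since by \eqref{e:frame} it is composed of geodesic flow maps and rotations. Now apply Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume $\Lambda\neq\emptyset$. For $0<r<\rho/2$, define
$$U_r:=\frac1{Lr}\int_\Lambda F_v^b\,d\nu(v)\in C^1(M),\qquad k(r):=\int_\Lambda\int_{-r}^r|K(E_v(0,y))|\,dy\,d\nu(v).$$
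The restriction of $\nu$ to $\Lambda$ is invariant. So for every continuous function $\varphi$ on $M$,
\begin{equation}\label{e:U}
\int_M\varphi\,U_r\,dA=\frac1r\int_\Lambda\int_{-r}^r\varphi(E_v(0,y))\,b(y/r)\,J(0,y)\,dy\,d\nu(v).
\end{equation}
In particular, $U_r$ does not depend on $L$.

The function $f(t)=b(t)-2b(2t)$ has integral zero. By the definition of $U_r$ and by \eqref{e:gradient},
$$U_r-U_{r/2}=\frac1{Lr}\int_\Lambda F_v^f\,d\nu(v),\qquad\Big|r\nabla U_r-\frac1{Lr}\int_\Lambda G_v\,d\nu(v)\Big|\leq\frac CL .$$
We integrate the bound of Lemma \ref{crossing} over $(v_1,v_2)\in\Lambda\times\Lambda$. The two terms containing $J_y$ contribute equally, by symmetry. We then apply Lemma \ref{average} with $\lambda=1$ and with $\lambda=|J_y|$. By \eqref{e:Jy} and invariance, $\int_\Lambda\int_R|J_y|\,dx\,dy\,d\nu\leq CLr\,k(r)$. Letting $L\to\infty$, we obtain
$$\|U_r-U_{r/2}\|_{L^2}^2+r^2\|\nabla U_r\|_{L^2}^2\leq C\Big(\eta+\frac{r\,k(r)}\eta\Big).$$
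Taking the infimum over $\eta>0$ gives
\begin{equation}\label{e:LP}
\|U_r-U_{r/2}\|_{L^2}^2+r^2\|\nabla U_r\|_{L^2}^2\leq C\sqrt{r\,k(r)} .
\end{equation}
Put $Q(r):=k(r)/r^3$. The function $U_r$ vanishes on $B(q,\rho)$, and its integral is at least $\nu(\Lambda)/2$ by \eqref{e:U}. So Lemma \ref{poincare} and \eqref{e:LP} give
\begin{equation}\label{e:measure}
\nu(\Lambda)^2\leq C\sqrt{Q(r)} .
\end{equation}

It remains to make $Q$ small. Let $Z=\{K=0\}$ and $Z_r=\{z:0<d(z,Z)\leq r\}$. We have $U_r(z)=0$ when $d(z,Z)>r$. So on $M\setminus Z$,
$$U_r=\sum_{j\geq0}\big(U_{2^{-j}r}-U_{2^{-j-1}r}\big).$$
Since $k$ is nondecreasing, \eqref{e:LP} yields $\|U_r\|_{L^2(M\setminus Z)}\leq C(r\,k(r))^{1/4}$. The product $KU_r$ vanishes outside $Z_r$, and $|K|\leq Cr$ on $Z_r$ because $K$ is $C^1$. By \eqref{e:U} and the Cauchy--Schwarz inequality,
$$k(r/2)\leq4r\int_M|K|\,U_r\,dA\leq Cr^2\operatorname{Area}(Z_r)^{1/2}(r\,k(r))^{1/4}.$$
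Equivalently,
$$Q(r/2)\leq C\operatorname{Area}(Z_r)^{1/2}\,Q(r)^{1/4}.$$
The sets $Z_r$ decrease to the empty set as $r\to0$, so their area tends to zero. Hence $Q(r/2)\leq\max\{1,Q(r)\}$ for small $r$, and the sequence $Q(2^{-j})$ is bounded for large $j$. The same inequality then shows that $Q(2^{-j})\to0$. By \eqref{e:measure}, $\nu(\Lambda)=0$. The assertion on ergodicity follows from Theorem \ref{Pesin}.
\end{proof}

\section{Proof of Theorem \ref{Main}}

A flat ray which is not closed must accumulate on a closed geodesic by Theorem \ref{B}, and this is what Theorem \ref{A} forbids.

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that $v\in\Lambda^+$ is not periodic, and choose $w\in\omega(v)$. By Lemma \ref{omega}, $w\in\Lambda_*$. By Theorem \ref{B}, $w$ is periodic. The forward orbit of $v$ lies in $\Lambda^+$ and enters every neighborhood of $w$. So $v$ is periodic by Theorem \ref{A}, a contradiction.

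Thus every vector of the compact set $\Lambda^+$ is periodic. Covering $\Lambda^+$ by finitely many of the neighborhoods given by Theorem \ref{A}, we get a common bound $\ell$ for the periods.

Finally, let $D$ be a compact subset of the universal cover $\tilde M$ which projects onto $M$. Every flat geodesic has a lift starting in $D$. So its free homotopy class is represented by a deck transformation $\phi$ with $d(D,\phi D)\leq\ell$. There are only finitely many such $\phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the Gauss--Bonnet theorem, $K\not\equiv0$. The preceding proof gives finitely many deck transformations $\phi$ such that every flat geodesic lifts to an axis of one of them. They are nontrivial, because the geodesics of $\tilde M$ are minimizing.

We use the flat strip theorem (\cite{EO}, \cite{OS}): in the absence of focal points, two distinct geodesics of $\tilde M$ at bounded distance from each other bound a flat strip. It applies to any two axes of $\phi$, and $\phi$ acts on the strip between them by a translation. Such a strip has width at most $2\operatorname{diam}M$, since it contains no lift of $q$. Hence the union of the axes of $\phi$, which is a closed set, is either one geodesic or one flat strip. This gives the stated description of $\Lambda$. The periodic orbits which lie in none of the strips are isolated in $\Lambda$, as there are finitely many pieces and each is compact.

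Each piece has dimension at most $2$, so $\nu(\Lambda)=0$. The flow is ergodic by Theorem \ref{Pesin}.
\end{proof}

We do not claim that the class $C^{10}$ in Theorem \ref{Main} is optimal. The proof of Theorem \ref{B} needs the nearly parallel returns to a strip of width $r$ to take much longer than $r^{-3}$, and \eqref{e:little} is what Proposition \ref{slow} requires for this. By \cite{Q}, the theorem fails in the class $C^{3,1/3}$, even when $K\leq0$. Theorem \ref{C} covers the classes in between, but we do not know whether flat geodesics must be closed there.

\begin{question}
Is every flat geodesic closed on a compact surface of genus $\geq2$ with a $C^4$ metric of nonpositive curvature?
\end{question}

\begin{thebibliography}{99}

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Encyclopedia Math. Appl. 115, Cambridge University Press, 2007.

\bibitem{BM} K. Burns and V. S. Matveev, \emph{Open problems and questions about geodesics}, arXiv:1308.5417.

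\bibitem{CX} J. Cao and F. Xavier, \emph{A closing lemma for flat strips in compact surfaces of non-positive curvature}, preprint, 2008.

\bibitem{EO} P. Eberlein and B. O'Neill, \emph{Visibility manifolds}, Pacific J. Math. \textbf{46} (1973), 45--109.

\bibitem{GKT} G. Galperin, T. Kr\"uger and S. Troubetzkoy, \emph{Local instability of orbits in polygonal and polyhedral billiards}, Comm. Math. Phys. \textbf{169} (1995), 463--473.

\bibitem{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology \textbf{19} (1980), 301--312.

\bibitem{L} T. Lefeuvre, \emph{On the singular set of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.16612.

\bibitem{LL} F. Liu and X. Liu, \emph{The ergodicity of geodesic flows on rank one manifolds of nonpositive curvature}, arXiv:2609.12381.

\bibitem{OS} J. J. O'Sullivan, \emph{Riemannian manifolds without focal points}, J. Differential Geom. \textbf{11} (1976), 321--333.

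\bibitem{P} Ya. B. Pesin, \emph{Geodesic flows on closed Riemannian manifolds without focal points}, Math. USSR-Izv. \textbf{11} (1977), 1195--1228.

\bibitem{Q} H. Qiu, \emph{A flat geodesic with a periodic asymptote}, arXiv:2610.30707.

\bibitem{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz and W. Wu, \emph{Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.

\bibitem{R} R. O. Ruggiero, \emph{Flatness of Gaussian curvature and area of ideal triangles}, Bol. Soc. Brasil. Mat. \textbf{28} (1997), 73--87.

\bibitem{W} W. Wu, \emph{On the ergodicity of geodesic flows on surfaces of nonpositive curvature}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{24} (2015), 625--639; arXiv:1309.6539.

\bibitem{WLW} W. Wu, F. Liu and F. Wang, \emph{On the ergodicity of geodesic flows on surfaces without focal points}, Ergodic Theory Dynam. Systems \textbf{43} (2023); arXiv:1812.04409.

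\end{thebibliography}

\end{document}
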